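\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\CC}{\mathbb{C}}
\nc{\PP}{\mathbb{P}}
\nc{\Gm}{\mathbb{G}_m}
\nc{\GO}{G(\mathbb{O})}
\nc{\GK}{G(\mathbb{K})}
\nc{\Gch}{{\check G}}
\nc{\g}{\mathfrak{g}}
\nc{\gch}{\check{\mathfrak g}}
\nc{\Nch}{\check{\mathcal N}}
\nc{\bO}{\mathbf{O}}
\nc{\Bun}{\on{Bun}}
\nc{\Gr}{\on{Gr}}
\nc{\Sph}{\on{Sph}}
\nc{\Dmod}{\mathfrak{D}}
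\nc{\Hol}{\on{Hol}}
\nc{\Perf}{\on{Perf}}
\nc{\Rep}{\on{Rep}}
\nc{\Sym}{\on{Sym}}
\nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}}
\nc{\Ext}{\on{Ext}}
\nc{\RHom}{\on{RHom}}
\nc{\bHom}{\mathbf{Hom}}
\nc{\bEnd}{\mathbf{End}}
\nc{\IC}{\on{IC}}
\nc{\id}{\on{id}}
\nc{\sub}{\mathrm{sub}}
\nc{\BM}{\mathrm{BM}}
\nc{\cH}{\mathcal{H}}
\nc{\cP}{\mathcal{P}}
\nc{\cQ}{\mathcal{Q}}
\nc{\cS}{\mathcal{S}}
\nc{\ol}{\overline}
\nc{\ula}{{\underline{\lambda}}}
\nc{\pair}[1]{\langle #1\rangle}

\begin{document}

\title[Arthur types of holonomic D-modules]{Arthur types of holonomic D-modules\\ and Borel--Moore homology stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an Arthur $SL_2$ to every irreducible holonomic D-module on $\Bun_G$, with arbitrary level structure. It measures the failure of the Hecke functors to be t-exact, and it is the same at all unramified points. It also locates the module in the Arinkin--Gaitsgory filtration, whose first step is the tempered category. Modulo larger types, the Hecke functors act through the centralizer of this $SL_2$. We deduce a categorical property (T) with optimal exponent. As a concrete consequence, we compute the Borel--Moore homology of the finite dimensional strata of $\on{Maps}(\Sigma,G)$ in a range that grows linearly with the poles.
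\end{abstract}

\maketitle

\section{Introduction}

\ssec{Overview}

This paper is about the ways in which an automorphic D-module can fail to be tempered. We first recall the filtration that records this failure and what is expected of it.

\sssec{}
Let $G$ be a connected reductive group and $X$ a smooth connected projective curve, both over $\CC$. Fix an effective divisor $D$ on $X$, possibly zero. Let $\Bun$ be the stack of $G$-bundles on $X$ with a trivialization along $D$. For $D=0$ we write $\Bun_G$.

The spherical category $\Sph_G$ acts on the DG category $\Dmod(\Bun)$ of D-modules at each point $x\in X-D$. Following Arinkin and Gaitsgory \cite{AG}, derived Satake then produces a full subcategory $\Dmod(\Bun)_Y$ for each closed $\Gch$-stable subset $Y$ of the nilpotent cone $\Nch$ of the dual group. We call this family the \emph{Arthur filtration}. The term $Y=\{0\}$ is the tempered category, and the objects right orthogonal to it are called anti-tempered.

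\sssec{}
This definition takes place on the dual side, and one wants to know what it means on $\Bun$. For the tempered term, Beraldo \cite{Be1} found an automorphic formula for the projector. He used it to show that $\omega_{\Bun_G}$ is anti-tempered for non-abelian $G$. The key step was the vanishing of the Borel--Moore homology of the indscheme $G[\Sigma]=\on{Maps}(\Sigma,G)$, for $\Sigma$ an affine curve. He later proved that cuspidal D-modules are tempered \cite{Be2}. F{\ae}rgeman and Raskin proved that the tempered part of $\Dmod(\Bun_G)$ does not depend on $x$ \cite{FR1}, and that the Hecke functors are t-exact on it \cite{FR2}.

\sssec{}
For the other terms the guide is Arthur's conjecture \cite{Ar}; see \cite[Section 18.5]{BZSV} for a categorical discussion. It suggests three statements about an irreducible automorphic sheaf:
\begin{itemize}
\item it determines a homomorphism $SL_2\to\Gch$, the same at all unramified points;
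\item the Hecke functors act on it through the centralizer of this $SL_2$, while the torus of $SL_2$ gives the cohomological degree;
\item this $SL_2$ determines its position in the Arthur filtration.
\end{itemize}
Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} give precise forms of these statements for \emph{every} irreducible holonomic D-module, at every level. We assume no Hecke eigenproperty, no condition on the characteristic variety and no regularity. Theorems \ref{thm:D} and \ref{thm:E} are applications, the latter to $G[\Sigma]$.

\ssec{The first three main results}

Let $\lambda$ be a dominant coweight of $G$ and $V_\lambda$ the corresponding irreducible representation of $\Gch$. We write $H_{V}=H_{V,x}$ for the Hecke functor of $V\in\Rep(\Gch)$ at $x$, and $H_\lambda=H_{V_\lambda}$. The cohomology modules of a complex $M$ are denoted by $\cH^i(M)$.

Nilpotent orbits $\bO\subseteq\Nch$ are ordered by closure. Each has a Jacobson--Morozov homomorphism $SL_2\to\Gch$, chosen so that its restriction $h_\bO:\Gm\to\Gch$ is dominant. Let $Z_\bO\subseteq\Gch$ be the centralizer of this $SL_2$.

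\begin{mainthm}\label{thm:A}
Let $F$ be an irreducible holonomic D-module on $\Bun$. There is a unique nilpotent orbit $\bO_F$ such that, for all $x\in X-D$ and all dominant $\lambda$,
\begin{equation}\label{eq:a}
\pair{\lambda,h_{\bO_F}}=\max\big\{\,i\ \big|\ F\text{ occurs in }\cH^i(H_{\lambda,x}F')\text{ for some irreducible holonomic }F'\,\big\}.
\end{equation}
Moreover, if $F$ occurs in some $\cH^i(H_{\lambda,x}F')$, then $\bO_F\geq\bO_{F'}$.
\end{mainthm}

We call $\bO_F$ the \emph{Arthur type} of $F$. Let $\cS_\bO$ be the category of semisimple holonomic modules all of whose summands have type $\bO$. For a semisimple module $M$, let $M_\bO$ be its largest summand in $\cS_\bO$. For $V\in\Rep(\Gch)$, let $V_i\in\Rep(Z_\bO)$ be the subspace on which $h_\bO$ has weight $i$.

\begin{mainthm}\label{thm:B}
The category $\cS_\bO$ is a module category over $\Rep(Z_\bO)$. Denoting the action by $*$, there are natural isomorphisms
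$$
\cH^i(H_{V,x}M)_\bO\simeq V_i*M\qquad\big(M\in\cS_\bO,\ V\in\Rep(\Gch),\ i\in\mathbb Z\big).
$$
\end{mainthm}

\begin{mainthm}\label{thm:C}
Let $Y\subseteq\Nch$ be closed and $\Gch$-stable. A bounded holonomic complex $M$ is right orthogonal to $\Dmod(\Bun)_Y$ if and only if no irreducible subquotient of its cohomology modules has type contained in $Y$.
\end{mainthm}

Thus, on bounded holonomic complexes, each of these orthogonality conditions is independent of $x$ and stable under truncations and subquotients. For $Y=\{0\}$ we get a criterion that does not mention the dual group.

\begin{cor}
An irreducible holonomic D-module is anti-tempered if and only if it occurs in nonzero degree in a Hecke transform $H_\lambda F'$ of an irreducible holonomic D-module $F'$.
\end{cor}

\begin{example}\label{ex:const}
Let $2\rho$ be the sum of the positive roots of $G$. It equals $h_\bO$ for the regular orbit. The functor $H_\lambda$ integrates over a Schubert variety of dimension $\pair{\lambda,2\rho}$. Its lowest intersection cohomology group makes the constant module occur in degree $-\pair{\lambda,2\rho}$ of its own transform, hence also in degree $\pair{\lambda,2\rho}$. So the constant module on each component has regular type. By Theorem \ref{thm:C}, $\omega_{\Bun}$ is right orthogonal to $\Dmod(\Bun)_Y$ for every $Y\neq\Nch$. For $Y=\{0\}$ and $D=0$, this is the first main theorem of \cite{Be1}.
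\end{example}

\begin{rem}[Related results]
The case $\bO=0$ of Theorem \ref{thm:B} is the holonomic case of the exactness theorem of \cite{FR2}. The independence of $x$ in \cite{FR1} uses the spectral action on $\Dmod(\Bun_G)$. We use neither that action nor the geometric Langlands equivalence for $X$, and this is why level structures cause no difficulty.

For automorphic \emph{functions}, the Arthur filtration is studied in \cite{GLR1}, and the unramified Arthur--Ramanujan conjecture is proved in \cite{GLR2}; the preprint \cite{OAI} treats cusp forms with level. Lysenko \cite{Ly} proposes a microlocal description of the filtration on nilpotent sheaves. A work entitled \emph{Geometric Arthur parameters} is cited in \cite{FK}; we have not seen it, and it may overlap with ours.
\end{rem}

\ssec{A spectral gap}

For the next two theorems, $G$ is almost simple and simply connected. Let $h_\sub$ be the cocharacter of the subregular orbit of $\Nch$, which is the largest non-regular orbit. Kazhdan's property (T) isolates the trivial representation. Its counterpart for D-modules reads as follows.

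\begin{mainthm}\label{thm:D}
\begin{enumerate}
\item An irreducible holonomic module of regular type is lisse, and it is constant if $D=0$. Consequently, for any holonomic module $M$, the module $\cH^i(H_\lambda M)$ is lisse (constant if $D=0$) whenever $|i|>\pair{\lambda,h_\sub}$.
\item For $X=\PP^1$ and $D=0$, every nilpotent orbit is the type of some irreducible holonomic module. In particular, the bound in (1) is attained for every $\lambda$.
\end{enumerate}
\end{mainthm}

\ssec{Borel--Moore homology stability}

\sssec{}
Let $g$ be the genus of $X$ and let $\Sigma=X-\{x_1,\dots,x_k\}$, with $k\geq1$. The indscheme $G[\Sigma]$ is stratified by schemes $G[\Sigma]^\ula$ of finite type, indexed by tuples $\ula=(\lambda_1,\dots,\lambda_k)$ of dominant coweights. A map lies in $G[\Sigma]^\ula$ if its expansion at each $x_s$ lies in $\GO t^{\lambda_s}\GO$. Set $\lambda=\sum_s\lambda_s$. The expected dimension of this stratum is
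$$
n=\pair{\lambda,2\rho}-(g-1)\dim G.
$$
The Borel--Moore homology of the whole of $G[\Sigma]$ vanishes \cite{Be1}, and its ordinary homology was found by Teleman \cite{Te}. We compute the Borel--Moore homology of each stratum, from the top degree downwards.

\sssec{}
Let $p_1,\dots,p_r\in\CC[\mathfrak t]$ be the basic invariants of $G$, of degrees $d_1,\dots,d_r$. Let $P_{\lambda_s}$ be the parabolic subgroup defined by $\lambda_s$. The directional derivative $\partial_{\lambda_s}p_j$ is invariant under the Weyl group of $P_{\lambda_s}$, so it gives a class in $H^{2d_j-2}(G/P_{\lambda_s})$. Let $\on{Kos}_\ula$ be the cohomology of the Koszul complex
$$
\Big(\bigotimes_s H^*(G/P_{\lambda_s})\Big)\otimes\Lambda(\varepsilon_1,\dots,\varepsilon_r),\qquad \deg\varepsilon_j=2d_j-3,\qquad d\varepsilon_j=\sum_s\partial_{\lambda_s}p_j .
$$
Finally, let $\Omega G$ be the topological based loop space of $G$.

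\begin{mainthm}\label{thm:E}
For all $i\leq\pair{\lambda,2\rho-h_\sub}-2g\dim G-2$, there is an isomorphism
$$
H^{\BM}_{2n-i}\big(G[\Sigma]^\ula,\CC\big)\simeq\Big(H^*(G)\otimes H^*(\Omega G)^{\otimes 2g}\otimes\on{Kos}_\ula\Big)^i .
$$
\end{mainthm}

\begin{rem}
For $G=SL_N$ and $\lambda=(a_1\geq\dots\geq a_N)$, we have $\pair{\lambda,2\rho-h_\sub}=\sum_{j\leq N/2}(a_j-a_{N+1-j})$. For $SL_2$ the range is $i\leq n-3g-5$, so it stops a bounded distance from the middle degree. Theorem \ref{thm:E} is a homological analogue of counting lattice points by means of a spectral gap, as in \cite{DRS}.
\end{rem}

\begin{rem}
Our results concern bounded holonomic complexes; we prove nothing about arbitrary D-modules. We do not classify the modules of a given type. We also do not claim that the range in Theorem \ref{thm:E} is optimal for each individual $\Sigma$.
\end{rem}

\ssec{The structure of the paper}

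Section \ref{sec:prelim} fixes notation and states the results that we quote. Sections \ref{sec:A}--\ref{sec:E} prove Theorems \ref{thm:A}--\ref{thm:E}, in this order.

\ssec{The main techniques and ideas}

\sssec{An algebra over $\gch^*$}
The maps from $F$ to all its Hecke transforms form a $\Gch$-equivariant algebra over $\gch^*$, analogous to the Plancherel algebra of \cite{BZSV}. For irreducible $F$, Schur's lemma singles out one nilpotent orbit in its support.

\sssec{Hard Lefschetz}
Under derived Satake, the Lefschetz operator of the Hecke correspondence is the tautological element of $\gch$. This goes back to Ginzburg \cite{Gi}, and the idea that the Lefschetz $SL_2$ should be Arthur's is already in \cite{Ar}. We use it to turn the amplitude of a Hecke functor into the order of nilpotence of an element of $\bO_F$.

\sssec{Cells}
Formula \eqref{eq:a} is modelled on Lusztig's $a$-function \cite{Lu}. Theorem \ref{thm:B} is modelled on Bezrukavnikov's description of truncated convolution in affine Weyl groups \cite{Bez}. We do not use their results.

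\section{Preliminaries and basic notations}\label{sec:prelim}

\ssec{Nilpotent orbits}

The cocharacter $h_\bO$ determines $\bO$. It is conjugate to its inverse, so $V_\lambda$ and $V_\lambda^*$ have the same top $h_\bO$-weight, namely $\pair{\lambda,h_\bO}$. For this reason, conventions that exchange $\lambda$ and $-w_0\lambda$ do not affect our estimates.

\begin{lem}\label{lem:orbits}
Let $e\in\bO$. Then $e^m\neq0$ on $V_\lambda$ if and only if $m\leq\pair{\lambda,h_\bO}$. If $\bO<\bO'$, then $\pair{\lambda,h_\bO}\leq\pair{\lambda,h_{\bO'}}$ for all dominant $\lambda$, with strict inequality for regular $\lambda$.
\end{lem}

\begin{proof}
The first claim is the representation theory of $SL_2$. It implies the weak inequality, since $e^m=0$ is a closed condition. So $h_{\bO'}-h_\bO$ is a nonzero, nonnegative combination of simple coroots of $\Gch$. This gives the strict inequality.
\end{proof}

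\ssec{Holonomic D-modules}

\sssec{}
Let $\Hol$ be the homotopy category of complexes on $\Bun$ with finitely many nonzero cohomology modules, all holonomic. A \emph{module} is an object of its heart. We use topological notation for the six functors. Thus, on a smooth stack $S$, the constant sheaf $\CC_S$ is $\omega_S[-2\dim S]$, and $\CC_S[\dim S]$ is a module. A module is \emph{lisse} if it is $\mathcal O$-coherent.

\sssec{}
A module has finite length on each quasi-compact open substack, but perhaps not globally. It is \emph{semisimple} if it is a locally finite direct sum of irreducible modules. A complex $M$ is semisimple if $M\simeq\bigoplus_i\cH^i(M)[-i]$ with each $\cH^i(M)$ semisimple.

A \emph{constituent of $M$ in degree $i$} is an irreducible subquotient of $\cH^i(M)$. By intermediate extension, whether $F$ is a constituent can be checked on any quasi-compact open substack on which $F$ is nonzero.

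\ssec{Hecke functors}

\sssec{}
Fix $x\in X-D$ and a coordinate $t$ at $x$. Put $\mathbb O=\CC[[t]]$ and $\mathbb K=\CC(\!(t)\!)$, and let $\Gr$ be the affine Grassmannian. The Hecke stack classifies two points $E,E'$ of $\Bun$ with an isomorphism away from $x$. Let $p$ and $q$ be the maps that remember $E$ and $E'$ respectively. Both are smooth-locally trivial fibrations with fiber $\Gr$. The action of $K\in\Sph_G$ is
$$
K\star M=p_*(M\,\widetilde\boxtimes\,K),
$$
where the twisted product is formed along $q$.

\sssec{}
Let $R=\Sym(\gch[-2])$, the ring of functions on $\gch^*$ with linear functions in degree $2$. Let $\Perf$ be the homotopy category of perfect $\Gch$-equivariant DG $R$-modules. The derived Satake theorem (\cite[Theorem 5]{BF}, \cite[Section 12]{AG}) is a monoidal equivalence between $(\Perf,\otimes_R)$ and the category of bounded holonomic objects of $\Sph_G$ supported on finitely many orbits. It sends $V_\lambda\otimes R$ to $\IC_\lambda$.

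So $\Perf$ acts on $\Hol$, and $H_V=(V\otimes R)\star-$. For a finite dimensional graded representation $W=\bigoplus W^n$, we put $H_W=\bigoplus H_{W^n}[-n]$.

\begin{lem}\label{lem:devissage}
Let $K\in\Perf$ and $M\in\Hol$, and let $F$ be a constituent of $K\star M$ in degree $i$. Then there is a constituent $F'$ of $M$, in some degree $j$, such that $F$ is a constituent of $K\star F'$ in degree $i-j$.
\end{lem}

\begin{proof}
The restriction of $K\star M$ to a quasi-compact open substack depends only on the restriction of $M$ to another such substack. There $M$ is a finite iterated extension of shifts of its constituents.
\end{proof}

\ssec{The Lefschetz operator}

\sssec{}
The relative determinant of the lattices $\g(\mathbb O)$ and $\on{Ad}_\gamma\g(\mathbb O)$ defines a line bundle on $\GO\backslash\GK/\GO$. It is multiplicative in $\gamma$, and with the appropriate sign it is ample on each Schubert variety. Its first Chern class gives maps $c_V:V\otimes R\to V\otimes R[2]$, hence natural transformations $c_V:H_V\to H_V[2]$.

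\begin{prop}\label{prop:HL}
If $M$ is a semisimple module, then $H_VM$ is a semisimple complex, and
$$
c_V^m:\cH^{-m}(H_VM)\longrightarrow\cH^m(H_VM)
$$
is an isomorphism for all $m\geq0$.
\end{prop}

\begin{proof}
We use Mochizuki's theorem \cite[Section 19.4]{Mo}. It says that, for a projective morphism of smooth varieties, the direct images of a semisimple holonomic D-module are semisimple and satisfy relative hard Lefschetz.

We may take $M$ irreducible and $V=V_\lambda$. Then $M\,\widetilde\boxtimes\,\IC_\lambda$ is irreducible. By adding level structure at $x$, we cover any quasi-compact open of $\Bun$ by a smooth scheme $S$, which is a torsor over it for a connected group. We can arrange that, over $S$, the support of the twisted product is closed in $S\times\PP^N$, with the hyperplane class a positive multiple of our Chern class. Pullback to $S$ embeds modules as a full subcategory closed under subquotients. So semisimplicity and hard Lefschetz descend from $S$. The splitting of $H_VM$ then follows from Deligne's criterion \cite{De}.
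\end{proof}

\begin{lem}\label{lem:kappa}
There is an equivariant linear map $\kappa:\gch^*\to\gch$ such that $c_V\in(\End(V)\otimes R^2)^\Gch$ is the function $\xi\mapsto\kappa(\xi)|_V$. It identifies the nilpotent cones of $\gch^*$ and $\gch$.
\end{lem}

\begin{proof}
The maps $c_V$ are natural in $V$, and multiplicativity gives $c_{V\otimes V'}=c_V\otimes1+1\otimes c_{V'}$. So, for fixed $\xi$, they form a derivation of the fiber functor, that is, an element $\kappa(\xi)\in\gch$.

Let $\mathfrak s$ be a simple ideal of $\gch$. Hard Lefschetz on the corresponding Schubert variety shows that $c_{\mathfrak s}\neq0$. By equivariance, $\kappa$ therefore maps $\mathfrak s^*$ isomorphically onto $\mathfrak s$.
\end{proof}

From now on we use $\kappa$ to view $\Nch$ inside $\gch^*$.

\ssec{De-equivariantization}

\sssec{}\label{sssec:deeq}
For $M,M'\in\Hol$, consider the graded $\Gch$-representation
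$$
\bHom(M,M')=\bigoplus_{n}\bigoplus_\lambda\Hom(M,H_\lambda M'[n])\otimes V_\lambda^* .
$$
This is the usual de-equivariantization, see \cite{ArG}. The composite of $a:M\to H_VM'[m]$ and $b:M'\to H_{V'}M''[n]$ is defined to be $H_V(b)\circ a$. We have the following properties.
\begin{enumerate}
\item The invariants of degree zero in $\bHom(M,M')$ are $\Hom(M,M')$.
\item $\bHom(H_VM,H_{V'}M')=\Hom(V,V')\otimes\bHom(M,M')$, compatibly with composition.
\item Each $\bHom(M,M')$ is an equivariant $R$-module, and composition is $R$-bilinear. A morphism $\phi\in(\Hom(V,V')\otimes R)^\Gch$ of $\Perf$ acts on $M$ as $\phi\cdot\id_M$.
\end{enumerate}
To see (3), note that $\phi\in(V\otimes R^n)^\Gch$ gives a natural transformation $\id\to H_V[n]$. These assemble into an algebra map $R\to\bEnd(M)$. Its image commutes with all morphisms. This follows from naturality and from the fact that the flip $V\otimes V'\simeq V'\otimes V$ exchanges $\phi\otimes\id$ and $\id\otimes\phi$ in $\Perf$.

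\ssec{The Arthur filtration}

\sssec{}
For $Y\subseteq\Nch$ closed and $\Gch$-stable, let $\Perf_Y\subseteq\Perf$ consist of the complexes whose cohomology is supported on $Y$. These are compact in $\Sph_G$, see \cite[Section 12]{AG}. The subcategory $\Dmod(\Bun)_Y$ is generated under colimits by the objects $K\star M'$, with $K\in\Perf_Y$ and $M'\in\Dmod(\Bun)$. Since $\Perf_Y$ is closed under duals,
\begin{equation}\label{eq:orth}
M\text{ is right orthogonal to }\Dmod(\Bun)_Y\iff K\star M=0\ \text{ for all }K\in\Perf_Y .
\end{equation}

\sssec{}\label{sssec:MV}
We will use that $\Perf_{Y_1\cup Y_2}$ is the thick subcategory generated by $\Perf_{Y_1}$ and $\Perf_{Y_2}$. Indeed, the equivariant DG modules supported on $Y$ are compactly generated by $\Perf_Y$. By Mayer--Vietoris for local cohomology, those supported on $Y_1\cup Y_2$ are generated by those supported on $Y_1$ or $Y_2$; see \cite{BIK} and \cite[Section 3]{AG}. The statement about compact objects then follows from \cite[Lemma 2.2]{Ne}.

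\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We first define $\bO_F$ using the fixed point $x$ and coordinate $t$. We then prove \eqref{eq:a} at $x$, and finally let $x$ move.

\ssec{The definition of the type}

\sssec{}
By a \emph{cone} we mean the zero set $Y\subseteq\gch^*$, possibly empty, of a homogeneous $\Gch$-stable ideal $I\subseteq R$. We say that $M\in\Hol$ \emph{avoids} $Y$ if
$$
\id_M\in I\cdot\bEnd(M).
$$
Since $R$ is central, if this holds for $I$ and for $J$, then it holds for $IJ$. So the condition depends only on $Y$, and an object that avoids two cones avoids their union. By Section \ref{sssec:deeq}, the condition is inherited by shifts, direct summands and Hecke transforms $H_VM$.

\sssec{}\label{sssec:section}
Let $W\to R$ be a map from a finite dimensional graded representation whose image generates $I$. It gives a natural transformation $r:H_W\to\id$. Take invariants of degree zero in the surjection $W\otimes\bEnd(M)\to I\cdot\bEnd(M)$. We find that
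\begin{equation}\label{eq:section}
M\text{ avoids }Y\iff r:H_WM\to M\text{ has a section}.
\end{equation}
In particular, a locally finite direct sum of objects that avoid $Y$ again avoids $Y$. If $F$ is irreducible, then $H_WF$ is semisimple, so $F$ avoids $Y$ if and only if $\cH^0(r)\neq0$.

\begin{prop}\label{prop:type}
For each irreducible module $F$ there is a unique nilpotent orbit $\bO_F$ with the following property: $F$ avoids a cone $Y$ if and only if $\bO_F\not\subseteq Y$.
\end{prop}

\begin{proof}
Consider the family of cones that $F$ does not avoid. It is closed under enlargement, and it does not contain the empty cone.

It contains $\Nch$. Indeed, for $\Nch$ we can take $W$ to be spanned by invariant polynomials of positive degree. A section of $r$ would then consist of elements of $\Ext^{<0}(F,F)=0$.

It is closed under intersection. Indeed, suppose that $\id_F\in(I+J)\bEnd(F)$. Projecting to invariants of degree zero, we write $\id_F=a+b$ with $a\in I\,\bEnd(F)$, $b\in J\,\bEnd(F)$ and $a,b\in\End(F)=\CC$. One of these two scalars is nonzero, so $F$ avoids one of the two cones.

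As $R$ is noetherian, the family has a least member $Y_F$, and $\emptyset\neq Y_F\subseteq\Nch$. This cone is not the union of two smaller ones, since $F$ would avoid both. There are finitely many nilpotent orbits, so $Y_F$ is the closure of a single orbit.
\end{proof}

\begin{cor}\label{cor:monotone}
Let $F'$ be irreducible and $K\in\Perf$. Every constituent $F$ of $K\star F'$ satisfies $\bO_F\geq\bO_{F'}$.
\end{cor}

\begin{proof}
The object $K$ is an iterated extension of shifts of the $\IC_\lambda$, so we may assume that $K=\IC_\lambda$. Then $F$ is a shifted summand of $H_\lambda F'$, and it avoids every cone that $F'$ avoids. Since $F$ does not avoid $\ol{\bO_F}$, neither does $F'$.
\end{proof}

\ssec{The amplitude of Hecke functors}

Let $V=V_\lambda$ and $m\geq0$. Let $Y_{V,m}$ be the cone cut out by the matrix coefficients of $c_V^m\in\End(V)\otimes R$. By Lemmas \ref{lem:orbits} and \ref{lem:kappa} and Proposition \ref{prop:type},
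\begin{equation}\label{eq:avoid}
F\text{ avoids }Y_{V,m}\iff m\leq\pair{\lambda,h_{\bO_F}}.
\end{equation}

\begin{prop}\label{prop:amplitude}
Let $F$ be irreducible. If $F'$ is irreducible and $F$ is a constituent of $H_\lambda F'$ in degree $i$, then $|i|\leq\pair{\lambda,h_{\bO_F}}$. For some $F'$, both degrees $i=\pm\pair{\lambda,h_{\bO_F}}$ occur.
\end{prop}

\begin{proof}
Put $m=|i|$. By Proposition \ref{prop:HL}, the identity of $F[m]$ factors as
$$
F[m]\longrightarrow H_VF'\xrightarrow{\ c_V^m\ }H_VF'[2m]\longrightarrow F[m].
$$
By Section \ref{sssec:deeq}, this composite lies in the ideal of $\bEnd(F)$ generated by the matrix coefficients of $c_V^m$. So $F$ avoids $Y_{V,m}$, and \eqref{eq:avoid} gives the bound.

Now put $m=\pair{\lambda,h_{\bO_F}}$, so that $F$ avoids $Y_{V,m}$. In Section \ref{sssec:section}, take $W=V\otimes V^*$, placed in degree $2m$ and mapped to $R$ by the matrix coefficients. The map $r$ is then
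$$
H_VH_{V^*}F[-2m]\xrightarrow{\ c_V^m\ }H_VH_{V^*}F\longrightarrow F,
$$
and it is nonzero on $\cH^0$. Decompose $H_{V^*}F$ into shifted irreducible modules. Since $c_V$ is natural, it respects this decomposition. So there is a summand $F'[-j]$ on which the composite is nonzero on $\cH^0$.

It follows that $F$ is a constituent of $H_VF'$ in both degrees $-j-2m$ and $-j$. By the bound already proved, these degrees are $-m$ and $m$.
\end{proof}

This proves \eqref{eq:a} at $x$. The formula determines $h_{\bO_F}$, hence $\bO_F$. Its right-hand side does not involve $t$, so $\bO_F$ is independent of the coordinate.

Combining Lemma \ref{lem:devissage}, Corollary \ref{cor:monotone} and Proposition \ref{prop:amplitude}, we get the form of the estimate that we will use later.

\begin{cor}\label{cor:estimate}
Let $M\in\Hol$, and let $F$ be a constituent of $H_\lambda M$ in degree $i$. Then $M$ has a constituent of type $\leq\bO_F$ in a degree $j$ with $|i-j|\leq\pair{\lambda,h_{\bO_F}}$.
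\end{cor}

\ssec{Moving the point}

It remains to compare the orbits defined at two points $x,y\in X-D$.

\sssec*{Step 1}
Choose an open $U\subseteq X-D$ containing $x$ and $y$, with an \'etale map $t:U\to\mathbb A^1$. Then $t-t(u)$ is a coordinate at each $u\in U$. The Hecke stack over $U$ therefore defines complexes $H_{W,U}F$ on $\Bun\times U$. For $W\to R$ as in Section \ref{sssec:section}, it also defines a map
$$
r_U:H_{W,U}F\longrightarrow F\boxtimes\CC_U .
$$
Let $i_u:\Bun\to\Bun\times U$ be the fiber over $u$. By proper base change, $i_u^*(r_U)$ is the map $r_u:H_{W,u}F\to F$ at $u$.

\sssec*{Step 2}
The complex $H_{\lambda,U}F$ is the projective direct image of a twisted product, which is a shifted irreducible module and is smooth-locally $F\boxtimes\CC_U\boxtimes\IC_\lambda$. As in Proposition \ref{prop:HL}, it follows that $H_{W,U}F$ is semisimple.

On such a product, the canonical map $i_u^*[-1]\to i_u^![1]$ is an isomorphism. This property passes to proper direct images and to summands, so it holds for each $\cH^j(H_{W,U}F)$. Now $i_u^*[-1]$ is left t-exact and $i_u^![1]$ is right t-exact. Hence $i_u^*[-1]$ sends each $\cH^j(H_{W,U}F)$ to a module. The same is true for $F\boxtimes\CC_U$, and we conclude that
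$$
\cH^0(r_u)=i_u^*\big(\cH^1(r_U)\big)[-1].
$$

\sssec*{Step 3}
The map $\cH^1(r_U)$ goes from a semisimple module to the irreducible module $F\boxtimes\CC_U[1]$. So it is either zero or a split surjection. Accordingly, $\cH^0(r_u)$ is zero for all $u$ or nonzero for all $u$. By Section \ref{sssec:section}, $F$ avoids the same cones at $x$ and at $y$. This completes the proof of Theorem \ref{thm:A}. \qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Fix $\bO$ and write $h=h_\bO$, $Z=Z_\bO$. Let $e\in\bO$ be the nilpotent element of the chosen $SL_2$. Let $I$ and $J$ be the ideals of $\ol\bO$ and of $\ol\bO-\bO$. We will specialize the category of semisimple complexes at the point $e$, so that the stabilizer of $e$ comes into play.

\ssec{A quotient category}

\sssec{}
Let $\cP\subseteq\Hol$ be the full subcategory of semisimple complexes whose constituents have types $\geq\bO$. It is stable under shifts and under the functors $H_V$. Every object of $\cP$ avoids $\ol\bO-\bO$, because its irreducible summands do.

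Let $\cQ$ have the same objects as $\cP$. Its morphisms are the invariants of degree zero in $\bHom(M,M')/I\,\bHom(M,M')$. The functor $\cP\to\cQ$ is full, since $\Gch$ is reductive.

\begin{lem}\label{lem:Q}
The functors $\cH^i(-)_\bO$ factor through $\cQ$, and $\cQ$ is idempotent complete. The functor $\cS_\bO\to\cQ$ is fully faithful. Its essential image consists of those $M$ with $\cH^i(M)_\bO=0$ for all $i\neq0$.
\end{lem}

\begin{proof}
Suppose that a morphism in $I\,\bHom(M,M')$ is nonzero on $\cH^i(-)_\bO$. Then the identity of some irreducible $F$ of type $\bO$ factors through a shift of it. So $F$ avoids $\ol\bO$, which is absurd. This proves the first claim, and with it the full faithfulness.

An object of $\cP$ with no constituent of type $\bO$ avoids $\ol\bO$, so it vanishes in $\cQ$. This gives the essential image. It also shows that, to split idempotents, we may assume that all constituents of $M$ have type $\bO$.

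In that case, write $M=\bigoplus\cH^i(M)[-i]$. Its endomorphisms in $\cP$ are triangular matrices of finite size, and those that vanish in $\cQ$ are strictly triangular. So an idempotent of $\cQ$ lifts to $\cP$. The lift is conjugate to its diagonal part, which splits.
\end{proof}

\ssec{Specialization at $e$}

\sssec{}
Let $\Gm$ act with weight $n$ in degree $n$. The stabilizer of $e$ in $\Gch\times\Gm$ is
$$
\Gamma=\{(\gamma,s)\mid\on{Ad}_\gamma e=s^2e\}=U_e\rtimes(Z\times\Gm).
$$
Here $U_e$ is the unipotent radical of the centralizer of $e$, and $\Gm$ is embedded by $s\mapsto(h(s),s)$. Let $\chi(\gamma,s)=s$. We view representations of $Z$ as representations of $\Gamma$ on which $U_e$ and this $\Gm$ act trivially.

The Lie algebra of $U_e$ has positive $h$-weights. So, for $V\in\Rep(\Gch)$, the subspaces $V_{\geq i}$ form a $\Gamma$-stable filtration, with graded pieces $V_i\otimes\chi^i$.

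\begin{lem}\label{lem:fiber}
Let $M,M'\in\cP$, and let $\bHom(M,M')_e$ be the fiber of the $R$-module $\bHom(M,M')$ at $e$. Then
$$
\Hom_\cQ(M,M')=\big(\bHom(M,M')_e\big)^\Gamma,
$$
and the functor $W\mapsto(W\otimes\bHom(M,M')_e)^\Gamma$ is exact on $\Rep(\Gamma)$.
\end{lem}

\begin{proof}
View $N=\bHom(M,M')/I\,\bHom(M,M')$ as an equivariant quasi-coherent sheaf on the affine variety $\ol\bO$. Let $\mathcal W$ be the equivariant vector bundle on $\bO=(\Gch\times\Gm)/\Gamma$ with fiber $W$.

Consider the kernel and the cokernel of $N\to H^0(\bO,N)$, and the groups $H^k(\bO,\mathcal W\otimes N)$ for $k>0$. Each of them is supported on $\ol\bO-\bO$, so each of its elements is killed by a power of $J$. Each of them is also a right module over $\bEnd(M)$, which acts $R$-linearly on $N$. But $\id_M\in J^n\bEnd(M)$ for every $n$. So all these groups vanish.

Now take invariants under the reductive group $\Gch\times\Gm$, using $H^0(\bO,\mathcal W\otimes N)^{\Gch\times\Gm}=(W\otimes N_e)^\Gamma$.
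\end{proof}

\begin{prop}\label{prop:action}
The category $\Rep(\Gamma)$ acts on $\cQ$, in such a way that $V\in\Rep(\Gch)$ acts by $H_V$ and $\chi$ acts by $[-1]$. For each $M\in\cQ$, the functor $W\mapsto W*M$ sends short exact sequences to split exact sequences.
\end{prop}

\begin{proof}
Let $\cQ^+$ be the category of pairs $(W,M)$, with $W\in\Rep(\Gamma)$ and $M\in\cP$, and with morphisms
$$
\Hom\big((W,M),(W',M')\big)=\big(\Hom(W,W')\otimes\bHom(M,M')_e\big)^\Gamma .
$$
The category $\Rep(\Gamma)$ acts on it by tensoring the first entry. By Lemma \ref{lem:fiber}, the functor $M\mapsto(\CC,M)$ embeds $\cQ$ fully faithfully in $\cQ^+$. By Section \ref{sssec:deeq}, we have $(V\otimes\chi^n,M)\simeq(\CC,H_VM[-n])$.

Let $0\to W'\to W\to W''\to0$ be exact. By Lemma \ref{lem:fiber}, the sequence $(W',M)\to(W,M)\to(W'',M)$ becomes short exact after applying $\Hom(T,-)$, for any $T\in\cQ^+$. So it is split exact.

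Since $\bO$ is quasi-affine, $\mathcal W$ is generated by global sections. Hence every $W$ is a quotient of a finite dimensional representation of $\Gch\times\Gm$. It follows that $(W,M)$ is a retract of an object of $\cQ$. As $\cQ$ is idempotent complete, $\cQ\to\cQ^+$ is an equivalence.
\end{proof}

\ssec{Exactness}

\sssec{}
Applying Proposition \ref{prop:action} to the filtration $V_{\geq i}$, we see that $H_VM$ has a natural filtration in $\cQ$, with graded pieces $(V_i*M)[-i]$. This filtration splits:
\begin{equation}\label{eq:split}
H_VM\simeq\bigoplus_i\,(V_i*M)[-i].
\end{equation}
So it remains to prove that $\Rep(Z)$ preserves the full subcategory $\cS_\bO\subseteq\cQ$. Indeed, the graded pieces then lie in distinct degrees. Applying $\cH^i(-)_\bO$ to the filtration gives the natural isomorphism of the theorem.

\sssec{}
Let $M\in\cS_\bO$, $V=V_\lambda$ and $m=\pair{\lambda,h}$. Put $T_\lambda=V_m$. As representations of $Z$, we have $V_{-m}\simeq V_m$. By \eqref{eq:split}, both $(T_\lambda*M)[m]$ and $(T_\lambda*M)[-m]$ are summands of $H_VM$ in $\cQ$.

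By Proposition \ref{prop:amplitude}, $\cH^i(H_VM)_\bO=0$ for $|i|>m$. The first summand shows that $\cH^i(T_\lambda*M)_\bO=0$ for $i<0$, and the second shows the same for $i>0$. By Lemma \ref{lem:Q}, $T_\lambda*M$ lies in $\cS_\bO$.

\sssec{}
The representations of $Z$ that preserve $\cS_\bO$ are closed under sums, tensor products and summands. Since $Z$ is reductive, it now suffices to check that the family $\{T_\lambda\}$ is closed under duals and jointly faithful.

For duals, we have $T_\lambda^*\simeq(V^*)_{-m}\simeq(V^*)_m=T_{-w_0\lambda}$. For faithfulness, note that $T_\lambda$ is a representation of the Levi subgroup $L\supseteq Z$ that centralizes $h$, and that it contains the highest weight vector of $V_\lambda$. The joint kernel in $L$ thus fixes all highest weight vectors, so it is unipotent. It is also normal in the reductive group $L$, so it is trivial. \qed

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

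\ssec{Modules of large type are orthogonal}

\begin{lem}\label{lem:kill}
Let $F$ be irreducible, with $\bO_F\not\subseteq Y$. Then $K\star F=0$ for all $K\in\Perf_Y$.
\end{lem}

\begin{proof}
The $R$-module $\Ext^*_R(K,K)$ is finitely generated and supported on $Y$. So it is killed by a power of the ideal of $Y$. Let $W\to R$ generate that power. Then $K\otimes W\to K$ is zero in $\Perf$, because morphisms in $\Perf$ are the invariants in the non-equivariant Ext groups. Hence $K\star r:K\star H_WF\to K\star F$ is zero. By \eqref{eq:section} it also has a section.
\end{proof}

Together with Lemma \ref{lem:devissage} and \eqref{eq:orth}, this proves the ``if'' direction.

\ssec{The converse}

Suppose that $M$ is killed by $\Perf_Y$, and yet has a constituent whose type lies in $Y$. Choose such a type $\bO$ that is minimal. Since $Y$ is closed, $\bO$ is minimal among the types of all constituents of $M$. Consider the thick subcategory
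$$
\mathcal I=\{K\in\Perf\mid K\star M\text{ has no constituent of type }\bO\}.
$$
We will construct a Koszul complex that both belongs and does not belong to $\mathcal I$.

\sssec*{Step 1}
Fix a regular dominant $\nu$, and put $V=V_\nu$ and $m=\pair{\nu,h_\bO}$. Let $Y'=Y_{V,m+1}\cap\Nch$. This is the union of the orbits $\bO'$ with $\pair{\nu,h_{\bO'}}\leq m$. By Lemma \ref{lem:orbits}, $\bO$ is a maximal orbit of $Y'$. So $Y''=Y'-\bO$ is closed, and $Y'=\ol\bO\cup Y''$.

By assumption, $\mathcal I$ contains $\Perf_{\ol\bO}$. It also contains $\Perf_{Y''}$. Indeed, by Lemma \ref{lem:devissage} and Corollary \ref{cor:monotone}, a constituent of $K\star M$ of type $\bO$ comes from a constituent $F'$ of $M$ of type $\leq\bO$. By minimality, $F'$ has type $\bO$. For $K\in\Perf_{Y''}$, Lemma \ref{lem:kill} then gives $K\star F'=0$.

By Section \ref{sssec:MV}, we conclude that $\Perf_{Y'}\subseteq\mathcal I$.

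\sssec*{Step 2}
Let $W$ be the direct sum of $V\otimes V^*$, placed in degree $2m+2$, and the span of the basic invariants in $R$. Map the first summand to $R$ by the matrix coefficients of $c_V^{m+1}$. The zero set of $W\to R$ is $Y'$. So the Koszul complex $K=\Sym_R(W\otimes R[1])$ lies in $\Perf_{Y'}$, and hence in $\mathcal I$.

The $h_\bO$-weights of $V\otimes V^*$ are at most $2m$. So each irreducible summand $V_\mu[-n]$ of $W$ has $n\geq\pair{\mu,h_\bO}+1$. The cone of the unit $R\to K$ is a finite iterated extension of the objects $\Lambda^jW\otimes R[j]$, with $j\geq1$. It is therefore an iterated extension of objects
$$
V_\mu\otimes R[-n]\qquad\text{with}\qquad n\geq\pair{\mu,h_\bO}.
$$

\sssec*{Step 3}
Let $a$ be the lowest degree in which $M$ has a constituent of type $\bO$. Let $\mu$ and $n$ be as in Step 2. By Corollary \ref{cor:estimate} and the minimality of $\bO$, the constituents of type $\bO$ of $H_\mu M[-n]$ lie in degrees $\geq a$. So the same holds for the cone of $M\to K\star M$.

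Hence the kernel of $\cH^a(M)\to\cH^a(K\star M)$ has no constituent of type $\bO$. It follows that $K\star M$ does have such a constituent. So $K\notin\mathcal I$, a contradiction. \qed

\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

In this section and the next, $G$ is almost simple and simply connected.

\ssec{Modules of regular type}

Let $F$ be irreducible of regular type. Let $(E,\varphi)$ be a point of its characteristic variety, so that $\varphi\in H^0(X,\g_E^*\otimes\Omega_X(D))$. We will show that $\varphi=0$, which means that $F$ is lisse.

\sssec*{Step 1}
Let $\lambda$ be dominant and put $d=\pair{\lambda,2\rho}$. By Propositions \ref{prop:amplitude} and \ref{prop:HL}, there is an irreducible $F'$ such that $F[d]$ is a summand of $H_\lambda F'=p_*P$. Here $P=F'\,\widetilde\boxtimes\,\IC_\lambda$ is an irreducible module on the closure of the stratum of modifications of type $\lambda$. On this closure, adjunction gives a nonzero map
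$$
p^*F[d]\longrightarrow P.
$$
The fibers of $p$ have dimension $d$, so the source lies in degrees $\leq0$. Hence the map is nonzero on $\cH^0$, and therefore surjective on $\cH^0$.

On the open stratum, $p$ and $q$ are smooth with connected fibers. There we get a surjection $p^*F[d]\to q^*F'[d]$ of irreducible modules, which must be an isomorphism.

\sssec*{Step 2}
Characteristic varieties are compatible with smooth pullback. So, at every point $(E,E')$ of the open stratum above $E$, the covector $p^*\varphi$ vanishes on the fiber of $q$.

That fiber is the orbit of $E$ under the automorphisms of $E'$ on the formal disc at $x$. An element $\xi\in\g_{E'}(\mathbb O)\subseteq\g_E(\mathbb K)$ gives a tangent vector to it, on which $p^*\varphi$ takes the value $\on{Res}_x\pair{\varphi,\xi}$. So $\varphi$ is orthogonal to $\g_{E'}(\mathbb O)$ under the residue pairing.

\sssec*{Step 3}
As $\lambda$ and $E'$ vary, these lattices run through all the $\GK$-conjugates of $\g(\mathbb O)$. Their span is $\GK$-stable, and it contains $\g_\alpha\otimes\mathbb K$ for each root $\alpha$. Since $\g$ is semisimple, the span is all of $\g(\mathbb K)$. So $\varphi$ vanishes on the punctured disc at $x$, and hence everywhere.

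\sssec*{Step 4}
If $D=0$, every lisse module is constant. Indeed, $\Gr\to\Bun_G$ is a torsor for $G[X-x]$ by \cite{DS}, and this ind-group is connected by \cite{LS}. The pullback of a lisse module to $\Gr$ is constant, since $\Gr$ is a union of simply connected projective varieties. The descent datum is then a locally constant homomorphism from $G[X-x]$ to a general linear group, so it is trivial.

Finally, let $M$ be a module and $|i|>\pair{\lambda,h_\sub}$. By Corollary \ref{cor:estimate} and Lemma \ref{lem:orbits}, all constituents of $\cH^i(H_\lambda M)$ have regular type. So this module is lisse. This proves (1).

\ssec{The projective line}

Let $X=\PP^1$ and $D=0$. Let $j:BG\to\Bun_G$ be the affine open embedding given by the trivial bundle. We use the theorem of V.~Lafforgue, in the form given in \cite[Section 3.1]{Be1}: the functor $K\mapsto K\star j_!\omega_{BG}$ is an equivalence $\Sph_G\simeq\Dmod(\Bun_G)$. Suppose that no irreducible module has type $\bO$.

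\sssec*{Step 1}
Let $K$ be the Koszul complex on a $\Gch$-stable graded space of generators of the ideal of $\ol\bO$. Then $M=K\star j_!\omega_{BG}$ lies in $\Hol$, and it is a compact object of $\Dmod(\Bun_G)_{\ol\bO}$.

By \cite{DG1,DG2}, the functor $\RHom(M,-)$ factors through restriction to a quasi-compact open substack, and it has bounded cohomological amplitude. By Lemma \ref{lem:kill}, it kills each irreducible module whose type is not contained in $\ol\bO$. So only the types $\bO'<\bO$ contribute to $\RHom(M,H_\mu M)$. By Corollary \ref{cor:estimate}, there is a constant $C$, independent of $\mu$, such that
\begin{equation}\label{eq:growth}
\Hom(M,H_\mu M[i])\neq0\implies i\leq C+\pair{\mu,h_{\bO'}}\ \text{ for some }\bO'<\bO .
\end{equation}

\sssec*{Step 2}
Let $V=V_\nu$ and $m=\pair{\nu,h_\bO}$. The map $c_V^m\otimes\id:V\otimes K\to V\otimes K[2m]$ is nonzero. To see this, pick $e\in\bO$ and extend scalars along the map $R\to\CC[u^{\pm1}]$ that evaluates at $ue$, where $\deg u=2$. The differential of $K$ becomes zero, and our map becomes $u^me^m\otimes\id\neq0$.

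By the equivalence above, $\Hom(M,H_{V^*\otimes V}M[2m])\neq0$. Every summand $V_\mu$ of $V^*\otimes V$ has $\pair{\mu,h_{\bO'}}\leq2\pair{\nu,h_{\bO'}}$. So \eqref{eq:growth} gives
$$
2\pair{\nu,h_\bO-h_{\bO'}}\leq C\qquad\text{for some }\bO'<\bO .
$$
If $\nu$ is a large multiple of a regular coweight, this contradicts Lemma \ref{lem:orbits}. Hence every type occurs.

A module of subregular type is not constant, by Example \ref{ex:const}. By Theorem \ref{thm:A}, it occurs in degree $\pair{\lambda,h_\sub}$ of some $H_\lambda F'$. This proves (2). \qed

\section{Proof of Theorem \ref{thm:E}}\label{sec:E}

Now $D=0$. We will realize $G[\Sigma]^\ula$ as a fiber of a Hecke map, and use Theorem \ref{thm:D} to compare this fiber with the homotopy fiber. Put
$$
a=\dim G,\qquad b=\dim\Bun_G=(g-1)a,\qquad m=\pair{\lambda,2\rho+h_\sub}+a .
$$

\ssec{The Hecke map}

Let $\iota:\on{pt}\to\Bun_G$ be the trivial bundle, and let $\Gr^\ula=\prod_s\Gr^{\lambda_s}$ be the product of the $\GO$-orbits. Modifying the trivial bundle at $x_1,\dots,x_k$ gives a map $\pi:\Gr^\ula\to\Bun_G$. Its fiber over $\iota$ is $G[\Sigma]^\ula$. Let $N=\pi_!\CC$.

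\begin{lem}\label{lem:N}
The complex $N$ lies in $\Hol$, and $\cH^j(N)$ is constant for $j>m$.
\end{lem}

\begin{proof}
The map $\iota$ is affine, with fibers of dimension at most $a$. So $\iota_!\CC$ lies in degrees $[0,a]$. The complex $N$ is obtained from it by acting, at each $x_s$, with the extension by zero of $\CC_{\Gr^{\lambda_s}}$. That object is an iterated extension of objects $\IC_\mu[-j]$ with $\mu\leq\lambda_s$ and $j\leq\pair{\lambda_s,2\rho}$.

By Theorem \ref{thm:D} and Example \ref{ex:const}, the non-constant irreducible modules are exactly those of non-regular type. Also $\pair{\mu,h_\sub}\leq\pair{\lambda_s,h_\sub}$, since $h_\sub$ is dominant. By Corollary \ref{cor:estimate}, the action at $x_s$ therefore raises the top degree of a non-constant constituent by at most $\pair{\lambda_s,2\rho+h_\sub}$.
\end{proof}

\ssec{The comparison map}

\sssec{}
Let $B=\RHom(\CC_{\Bun_G},\CC_{\Bun_G})$. By \cite{AB}, $H^*(B)$ is the free graded commutative algebra on the K\"unneth components of the characteristic classes $p_j$ of the universal bundle. These are
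$$
\alpha_j\in H^{2d_j},\qquad\beta_{j,1},\dots,\beta_{j,2g}\in H^{2d_j-1},\qquad f_j\in H^{2d_j-2}.
$$
Since $B$ is commutative with free cohomology, it is formal. All the generators have degree $\geq2$, so the Koszul resolution of the $B$-module $\CC$ has its generators in degrees $\geq0$. Hence the derived functor $-\otimes_B\CC$ preserves lower bounds on cohomological degree.

\sssec{}
We have $\RHom(\CC_{\Bun_G},\iota_*\CC)=\CC$. So, for $M\in\Hol$, composition gives a natural map
$$
\theta_M:\RHom(M,\CC_{\Bun_G})\otimes_B\CC\longrightarrow\RHom(M,\iota_*\CC).
$$

\begin{lem}\label{lem:theta}
The map $\theta_N$ is an isomorphism on cohomology in degrees $\leq-m-a-2$.
\end{lem}

\begin{proof}
The map $\theta_M$ is an isomorphism for $M=\CC_{\Bun_G}$. By Lemma \ref{lem:N}, it is therefore an isomorphism for $M=\tau^{>m}N$. So $\theta_N$ has the same cone as $\theta_M$ for $M=\tau^{\leq m}N$.

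For the t-structure on $\Hol$, the complex $\iota_*\CC$ lies in degrees $\geq-a$, and $\CC_{\Bun_G}$ lies in degree $b\geq-a$. So, for $M=\tau^{\leq m}N$, the source and the target of $\theta_M$ lie in degrees $\geq-m-a$. The cone lies in degrees $\geq-m-a-1$.
\end{proof}

\ssec{The two sides}

\sssec{}
By base change, the target of $\theta_N$ is dual to the compactly supported cohomology of $G[\Sigma]^\ula$. Its cohomology in degree $i-2n$ is thus $H^\BM_{2n-i}(G[\Sigma]^\ula,\CC)$.

Both $\Gr^\ula$ and $\Bun_G$ are smooth, and their dimensions differ by $n$. So $\pi^!\CC\simeq\CC[2n]$, and the source of $\theta_N$ is
$$
\big(\mathrm{R}\Gamma(\Gr^\ula,\CC)\otimes_B\CC\big)[2n].
$$
Lemma \ref{lem:theta} now gives
\begin{equation}\label{eq:EM}
H^\BM_{2n-i}\big(G[\Sigma]^\ula,\CC\big)\simeq H^i\big(\mathrm{R}\Gamma(\Gr^\ula,\CC)\otimes_B\CC\big)
\end{equation}
for all
$$
i\leq2n-m-a-2=\pair{\lambda,2\rho-h_\sub}-2g\dim G-2 .
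$$

\sssec{}
It remains to compute the right-hand side of \eqref{eq:EM}. The variety $\Gr^\ula$ is an affine bundle over $\prod_sG/P_{\lambda_s}$, so it is formal. Since $B$ is free, the map $B\to\mathrm{R}\Gamma(\Gr^\ula,\CC)$ is determined up to homotopy by the images of the generators in cohomology.

The classes $\alpha_j$ go to zero, because the modified bundle is trivialized along $\Sigma$. The classes $\beta_{j,l}$ go to zero, because their degree is odd.

To find the image of $f_j$, we work equivariantly for the maximal torus $T$. At a fixed point $(t^{\mu_s})_s$, the modified bundle is induced from a $T$-bundle of degree $\mu=\sum_s\mu_s$, up to a sign that depends only on conventions. The value of $f_j$ there is the polynomial
$$
\xi\longmapsto\int_Xp_j\big(\xi\pm\mu\,[\on{pt}]\big)=\pm\sum_s\partial_{\mu_s}p_j(\xi),\qquad\xi\in\mathfrak t .
$$
By localization, $f_j$ goes to $\pm\sum_s\partial_{\lambda_s}p_j$.

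\sssec{}
We now apply the Koszul resolution of $\CC$ over $B$. The classes $f_j$ contribute $\on{Kos}_\ula$. The classes $\alpha_j$ contribute an exterior algebra on generators of degrees $2d_j-1$, which is $H^*(G)$. The classes $\beta_{j,l}$ contribute $2g$ copies of the symmetric algebra on generators of degrees $2d_j-2$, which is $H^*(\Omega G)$. This proves Theorem \ref{thm:E}. \qed

\end{document}
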